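# A REPRESENTATION OF THE SCALING LIMIT OF THE MINIMUM SPANNING ARBORESCENCE

Claude

*Autonomous unpublished manuscript*

We study the global shape of the minimum spanning arborescence of the complete directed graph with i.i.d. edge weights. Starting from a representation of the spacings of the weights by independent exponential variables, we prove that this tree, with distances divided by $\sqrt n$, converges to a continuum tree, which we construct by cutting and gluing segments. As a rooted space, the limit is neither the Brownian continuum random tree nor a multiple of it.

**1. Introduction.** The two classical random spanning trees of the complete graph on $n$ vertices have very different shapes. The uniform spanning tree has diameter of order $\sqrt n$ and converges after rescaling to the Brownian continuum random tree (CRT) of Aldous [4, 5]. The minimum spanning tree has diameter of order $n^{1/3}$ [3], and its scaling limit was constructed by Addario-Berry, Broutin, Goldschmidt and Miermont [2].

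The oriented counterpart of the latter is the minimum spanning arborescence. It is computed by the contraction algorithm of Chu and Liu [8] and Edmonds [9]. Hansen [11] obtained limit laws for its weight by comparison with a random mapping, and a recent central limit theorem is due to Bagchi, de la Fuente and Krishnan [6]. Ray and Sen [13] studied it on general graphs through a loop-contracting random walk. Bagchi and Ray [7] showed that, on the complete graph, it looks locally like the uniform spanning tree. These results concern the weight and the local structure. As far as we know, the scaling limit has remained an open problem, and the aim of this article is to find it.

Let $V$ be a set of $n\ge2$ vertices with a root $\rho$. Give the ordered pairs $(u,v)$, $u\ne v$, i.i.d. positive weights $w(u,v)$. We call $u$ the tail and $v$ the head of the edge $(u,v)$. An *arborescence* is a spanning tree with all its edges directed toward $\rho$, and $T_n$ is the arborescence of minimal total weight. Distances in $T_n$ count edges and ignore orientation. We assume that the weights have a density $h$ such that

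$$(1.1)\qquad h(0)>0,\qquad h(x)=h(0)+O(x)\quad\text{as }x\downarrow0 .$$

Uniform and exponential weights are examples.

Our approach comes from the work of Kratz and Picco [12] on the random energy model. They subtract the lowest energy and represent the remaining spacings by independent exponential variables. They use the fact that the configurations carrying the order statistics are independent of their values. Finally, they show that an initial part of the resulting sequence approximates the whole Gibbs measure. The contraction algorithm also works by subtracting minima, so the same plan can be followed for $T_n$. Section 2 gives the representation and its consequences. It allows us to answer three questions.

First, how much of the representation is needed to see the shape of $T_n$? We show in Theorem 3.1 that the part built on the first $b\sqrt n$ vertices approximates $T_n$ within $O(b^{-1/4}\sqrt n)$, with high probability when $b$ is large.

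Second, is there a scaling limit? Theorem 3.2 states that $T_n$, with distances divided by $\sqrt n$ and the uniform measure, converges in law in the rooted Gromov–Hausdorff–Prokhorov sense. The limit $\mathcal T$ does not depend on $h$, and is described explicitly by a Poisson process.

Third, is $\mathcal T$ the CRT, as the local picture suggests? It is not. Roughly speaking, a small ball around the root carries at most half the mass of a ball around a typical point; see Section 3.2 and Corollary 3.1. This comparison is between rooted spaces. We do not decide whether the two laws still differ when the root is forgotten.

## 2. Some results involving order statistics and clusters.

2.1. *Notation and recollections.* The letter $C$ denotes absolute constants, and $F_j$ is the distribution function of a sum of $j$ independent standard exponential variables. The weights are standard exponential until Property 3. By symmetry, we may take $\rho$ uniform on $V$ and independent of the weights.

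For a rooted tree $T$ on a subset of $V$, let $\bar T$ be its vertex set with the graph distance divided by $\sqrt n$ and the uniform probability measure. The distance $d_{\rm GHP}$ between two compact rooted spaces with probability measures is the infimum, over isometric embeddings in a common space, of the sum of the distance between the roots, the Hausdorff distance and the Prokhorov distance. It defines a Polish space [1].

We normalize the CRT as the limit of the rescaled uniform tree. If $z,z'$ are sampled independently from its measure, then $d(\rho,z)$ and $d(z,z')$ both have distribution function $1-e^{-r^2/2}$. The lengths of the three branches spanned by $\rho,z,z'$ have joint density $se^{-s^2/2}$, where $s$ is their sum [5].

We use the first step of Rényi's representation of order statistics [14]:

(2.1) *For $k$ independent standard exponential variables, the index of the minimum is uniform, $k$ times the minimum is standard exponential, and the $k-1$ excesses over the minimum are standard exponential. All these variables are independent.*

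We now recall the contraction algorithm, in the version that grows a single path [10]. It maintains potentials $\varphi(u)$, initially zero, and a list of disjoint sets called *clusters*. The last cluster of the list is *active* and the others are *waiting*. Initially the list consists of one fixed singleton.

As long as the active cluster $S$ is not $V$, choose the edge $e_S=(u,v)$, with $u\in S$ and $v\notin S$, that minimizes $w(u,v)-\varphi(u)$. Call the minimum $\delta_S$, and add it to the potential of every vertex of $S$.

- If $v$ has not been visited, the edge is *forward*, and $\{v\}$ is appended to the list.
- Otherwise the edge is *backward*. The cluster containing $v$ and all the later ones are replaced by their union, which is called their *parent*.

The edge chosen by a singleton is the lightest edge leaving that vertex, and we call it the vertex's *first choice*. The children of a cluster, with their edges, form a directed cycle. In particular, the head of $e_S$ lies in the parent of $S$.

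The root is used only at the end, to define the *exit* $x(S)$ of each cluster. Put $x(V)=\rho$, and let $S$ have parent $S'$. If $x(S')\in S$, put $x(S)=x(S')$ and discard $e_S$. Otherwise keep $e_S$ and let $x(S)$ be its tail. The following fact is classical [8, 9].

LEMMA 2.1. *The kept edges form $T_n$. Every cluster $S$ spans a subtree of $T_n$ directed toward $x(S)$.*

PROOF. Removing one edge from the cycle of children of a cluster leaves a directed path. By induction, the kept edges inside $S$ therefore form a tree directed toward $x(S)$.

All the $\delta_S$ are nonnegative, and by construction

$$w(u,v)\ge\sum_{S:\,u\in S,\ v\notin S}\delta_S ,$$

with equality for the chosen edges. An arborescence leaves every cluster that does not contain $\rho$, so its weight is at least $\sum_{S\not\ni\rho}\delta_S$. The kept edges leave each such cluster once and leave no other cluster. They thus attain the bound. The minimizer is almost surely unique. $\square$

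2.2. *New results.* Our starting point is the analogue of the representation in [12]. This use of the lack of memory also underlies the loop-contracting walk of [13].

PROPOSITION 2.1. *Given the previous steps, let $S$ be the active cluster. The tail of $e_S$ is uniform on $S$, its head is uniform on $V\setminus S$, and*

$$(2.2)\qquad \delta_S=\frac{W_S}{|S|(n-|S|)},$$

*where $W_S$ is standard exponential. These three variables are independent.*

PROOF. By (2.1) and induction, the quantities $w(u,v)-\varphi(u)$ attached to the edges not yet chosen are independent standard exponential variables, given the previous steps. No edge leaving $S$ has been chosen before. Apply (2.1) to these edges. $\square$

The clusters depend only on the heads. Given all the heads, the tails and the $W_S$ are independent. Descending from $V$, we see that each exit $x(S)$ is uniform on $S$, given all the heads and the tails chosen by clusters that do not contain $S$.

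From now on we label the vertices $1,\dots,n$ in order of visit, so that clusters are intervals of integers. *Stage $m$* is the moment at which vertex $m+1$ is discovered, and $A_m=[a_m,m]$ is the cluster that discovers it. Stage $n$ is the end of the algorithm, and $A_n=V$. Let $\mathcal F_m$ be generated by the heads chosen up to stage $m$ and the tails chosen by the clusters formed before $A_m$.

Let $T[m]$ be the following tree on $[1,m]$, rooted at $x(A_m)$. We keep the edges of the clusters waiting at stage $m$, take their tails as exits, and apply the rule above inside each of these clusters and inside $A_m$. This tree is determined by $\mathcal F_m$ and $x(A_m)$.

Now let $m$ be a stopping time, and write

$$a=a_m,\qquad b=m/\sqrt n .$$

We assume $b\ge1$. Through Proposition 2.3, *probabilities are conditional on $\mathcal F_m$.*

Let $m=m_0<m_1<\dots<m_N=n$ be the labels $\ell\ge m$ for which $m\in A_\ell$. The $i$th *block* is $B_i=[m_{i-1}+1,m_i]$, and $\sigma_i$ is its size. It is reached by the *entering edge*, which is the edge chosen by $A_{m_{i-1}}$. It ends with the *closing edge*, the first subsequent edge whose head lies in $[1,m_{i-1}]$. Call this head $y_i$. A block is *simple* if the closing edge is its only backward edge. In that case the first choices in the block form the path

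$$m_{i-1}+1\to m_{i-1}+2\to\dots\to m_i\to y_i .$$

Let $\mathcal B$ be generated by $\mathcal F_m$ and the internal histories of all the blocks. These histories include the edges inside the blocks and the tails of the closing edges. By Proposition 2.1, the law of the history of $B_i$, given the past, depends only on $m_{i-1}$. Given $\mathcal B$, the $y_i$ are independent and uniform on $[1,m_{i-1}]$. Put

$$Q=\sum_i\frac{\sigma_i^2}{m_i^2},\qquad R=\sum_{B_i\text{ not simple}}\frac{\sigma_i}{m_i}.$$

LEMMA 2.2. *A label $\ell>m$ is one of the $m_i$ with probability at most $\ell/n$. Given the past and $m_{i-1}=\ell$,*

$$(2.3)\qquad \mathbb P[\sigma_i>j]\le(1-\ell/n)^j,\qquad \mathbb P[B_i\text{ not simple}]\le 2n/\ell^2 .$$

*Moreover, $\mathbb E[Q]\le3/b^2$ and $\mathbb E[R]\le4/b$.*

PROOF. If $\ell>m$ is one of the $m_i$, its first choice is backward. This has probability $(\ell-1)/(n-1)\le\ell/n$.

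Given $m_{i-1}=\ell$, each new vertex closes the block by its first choice with probability at least $\ell/n$. This gives the first bound in (2.3), and $\mathbb E[\sigma_i^2]\le2n^2/\ell^2$. The probability that the block is not simple is at most

$$\sum_{j\ge1}(1-\ell/n)^{j-1}\frac{j-1}{n-1}\le \frac{2n}{\ell^2}.$$

The block therefore contributes at most $2n^2/\ell^4$ to $\mathbb E[Q]$ and, by Cauchy–Schwarz, at most $2n^{3/2}/\ell^3$ to $\mathbb E[R]$. Sum these bounds with weight $1$ for $\ell=m$ and weight $\ell/n$ for $\ell>m$. $\square$

To generate the tails of the entering edges, draw variables $u_i$ uniform on $[1,m_{i-1}]$, independently given the heads and $\mathcal B$. The tail of the $i$th entering edge is $u_i$ if $u_i\in A_{m_{i-1}}$. Otherwise it is an independent uniform vertex of that cluster.

For a vertex $z$, define two *lineages* by $X_N=\rho$, $Z_N=z$ and

$$(2.4)\qquad X_{i-1}=\begin{cases}u_i,&X_i\in B_i,\\ X_i,&\text{otherwise,}\end{cases}\qquad\quad Z_{i-1}=\begin{cases}y_i,&Z_i\in B_i,\\ Z_i,&\text{otherwise.}\end{cases}$$

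A lineage *visits* $B_i$ if its $i$th term belongs to $B_i$. Take $z$ uniform and independent of everything else. Downward induction gives the following fact.

(2.5) *Given $\mathcal B$, the lineages $X$ and $Z$ are independent and have the same law. The variable $X_i$ is uniform on $[1,m_i]$, and is independent of which blocks $B_j$, $j>i$, are visited by $X$ and of the places where they are visited.*

In particular, given $\mathcal B$, the two lineages visit a common block with probability at most $Q$. Each of them visits a nonsimple block with probability at most $R$. The event $G=\{X_0\ge a\}$ has probability $1-(a-1)/m$.

PROPOSITION 2.2. *On $G$, each $T[m_i]$ is a subtree of $T_n$, with root $X_i$. Furthermore:*

(i) *If $X_i\notin B_i$, the closing edge is the only edge of $T_n$ between $B_i$ and $[1,m_{i-1}]$.*

(ii) *If $X_i\in B_i$, the only such edges are the entering edge, whose tail is $u_i$, and possibly the closing edge.*

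(iii) *If $X_i\in B_i$ and $B_i$ is simple, then $B_i$ splits into the path $m_{i-1}+1\to\dots\to X_i$, attached to $u_i$, and the remaining path, attached to $y_i$.*

PROOF. Once a lineage is in $[1,m]$, it no longer moves. On $G$ we therefore have $X_i\ge a$ for every $i$.

Suppose that $x(A_{m_i})=X_i$, as is the case for $i=N$. Let $S$ be the cluster formed by the closing edge of $B_i$. The cluster $A_{m_i}$ is obtained from $S$ by zero or more further mergers with waiting clusters, which all lie in $[1,a-1]$. Since $X_i\ge a$, the edges of these waiting clusters are kept, the backward edges causing these further mergers are discarded, and $x(S)=X_i$.

The children of $S$ are $A_{m_{i-1}}$, clusters covering $B_i$, and possibly some waiting clusters in $[1,a-1]$, whose edges are kept. If $X_i\notin B_i$, then $A_{m_{i-1}}$ inherits the exit $X_i$ and the entering edge is discarded. If $X_i\in B_i$, the entering edge is kept. Its tail is $u_i$, because $u_i=X_{i-1}\ge a$. In both cases $x(A_{m_{i-1}})=X_{i-1}$.

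This completes the induction. It also shows that all the clusters waiting at any stage $m_i$ keep their edges, so $T[m_i]\subset T_n$. The three assertions follow from the description of the children of $S$. $\square$

In view of (iii), we measure the lengths of the lineages by

$$D=\sum_{B_i\text{ simple}}(X_i-m_{i-1})\mathbb 1_{\{X_i\in B_i\}},\qquad D'=\sum_{B_i\text{ simple}}(m_i-Z_i+1)\mathbb 1_{\{Z_i\in B_i\}} .$$

PROPOSITION 2.3. *Uniformly in $y\ge0$,*

$$(2.6)\qquad \mathbb P[D+D'<y]=F_2(ym/n)+O(1/b+m/n).$$

*The same estimate, with $F_1$ in place of $F_2$, holds for each of $D$ and $D'$.*

PROOF. We may assume $m\le n/2$. By (2.5), $D$ and $D'$ are independent and identically distributed given $\mathcal B$.

Take two independent uniform vertices, and consider their lineages of type $Z$, built with the same $y_i$. They can be coupled with conditionally independent lineages until they first visit a common block. If a lineage of type $Z$ visits only simple blocks, its length is the number of first choices that must be followed from its starting vertex to reach $[1,m]$. Thus $(D,D')$ is within total variation distance $\mathbb E[Q+2R]\le C/b$ of the pair of these numbers.

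Given $\mathcal F_m$, the first choices of the vertices outside $[1,m]$ are independent, each uniform among the other vertices. Generate the two orbits by independent uniform draws from $V$. Let $g,g'$ be the numbers of draws outside $[1,m]$ before each orbit stops. They are independent, and $\mathbb P[g\ge j]=(1-m/n)^j$. The simulation is exact unless two draws outside $[1,m]$ coincide, which has probability at most

$$\frac{\mathbb E[(g+g')^2]}{n-m}\le \frac C{b^2}.$$

Finally, the distribution function of $gm/n$ is uniformly within $Cm/n$ of $F_1$. $\square$

We end this section with the beginning of the algorithm. Let $0<\tau_1<\tau_2<\cdots$ be a Poisson process of intensity $t\,dt$. Given this process, let the $\eta_j$ be independent and uniform on $(0,\tau_j)$. Define real intervals $S_j=[\alpha_j,\tau_j]$ recursively by

$$(2.7)\qquad \alpha_j=\min\big(\{\eta_j\}\cup\{\alpha_i:\ i<j,\ \eta_j\in S_i\}\big).$$

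Given these intervals, let the $\chi_j$ be independent and uniform on $S_j$.

Let $m(1)<m(2)<\cdots$ be the labels whose first choice is backward, with $m(k)=n$ if there are fewer than $k$ of them. These are stopping times.

LEMMA 2.3. *Fix $k$. With probability tending to $1$, the nonsingleton clusters formed up to stage $m(k)$ are exactly $A_{m(1)},\dots,A_{m(k)}$. For $j\le k$, consider*

- *the label $m(j)$,*
- *the head of its first choice,*
- *the label $a_{m(j)}$,*
- *the tail chosen by $A_{m(j)}$, replaced by the exit $x(A_{m(k)})$ when $j=k$.*

*Divided by $\sqrt n$, these variables converge jointly in law to $(\tau_j,\eta_j,\alpha_j,\chi_j)_{j\le k}$. Moreover, $\tau_k/\sqrt{2k}\to1$ and $\alpha_k/\tau_k\to0$ in probability as $k\to\infty$.*

PROOF. The first choices of the labels $\ell$ are backward independently, with probabilities $(\ell-1)/(n-1)$. This gives the Poisson limit. A cluster that has just been formed, with largest label $\ell$, chooses another backward edge with probability at most $\ell/n$. This gives the first assertion. The heads, the tails and the exit are uniform on the required intervals, and (2.7) is the merging rule. The joint convergence follows.

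The variable $\tau_k^2/2$ is a sum of $k$ standard exponential variables, so $\tau_k/\sqrt{2k}\to1$. Given $\tau_k$, the unordered points $(\eta_i,\tau_i)$, $i<k$, are independent and uniform on the triangle $0<y<t<\tau_k$. Fix $\varepsilon\in(0,1/2)$. With probability tending to $1$, one of them satisfies $\eta_i<\varepsilon\tau_k$ and $\tau_i>(1-\varepsilon)\tau_k$. If also $\eta_k<(1-\varepsilon)\tau_k$, then $\alpha_k<\varepsilon\tau_k$. Hence $\limsup_k\mathbb P[\alpha_k\ge\varepsilon\tau_k]\le\varepsilon$. As $\varepsilon$ is arbitrary, $\alpha_k/\tau_k\to0$. $\square$

**3. Applications to the minimum spanning arborescence.** We can now turn to the three questions of the Introduction.

3.1. *Approximation of the tree.* The following estimate is uniform in $n$. The decomposition into scales in its proof follows the idea of Aldous's compactness argument for line-breaking [4].

THEOREM 3.1. *Let $m$ be a stopping time and $b=m/\sqrt n$. On $\{b\ge1\}$,*

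$$(3.1)\qquad \mathbb P\big[d_{\rm GHP}(\bar T_n,\bar T[m])>Cb^{-1/4}\,\big|\,\mathcal F_m\big]\le\frac{a_m-1}{m}+Cb^{-1/8}.$$

PROOF. We condition on $\mathcal F_m$. On $G$, the tree $T[m]$ is a subtree of $T_n$. Let $p(z)$ be the vertex of $T[m]$ nearest to $z$, so that $p(\rho)=X_0$ is the root of $T[m]$.

*Distances.* Put $b_j=(5/4)^jb$ for $j\ge0$. Say that $B_i$ has *scale $j$* if $b_j\le m_{i-1}/\sqrt n<b_{j+1}$. By Lemma 2.2, the expected number of blocks of scale $j$ is at most $3b_j^2$. By (2.3), the probability that one of them has more than $b_j^{-1/2}\sqrt n$ vertices is at most $3b_j^2\exp(1-b_j^{1/2})$.

A *chain* is a sequence of blocks in which the successor of $B_i$ contains $u_i$ or $y_i$. If $B_i$ has scale $j$, then, given $\mathcal B$, each of these two points falls in a block of scale $j$ with probability at most $1/5$. These points are independent for different blocks. The expected number of chains of $k+1$ blocks of scale $j$ is therefore at most $3b_j^2(2/5)^k$.

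Consequently, outside an event of probability at most

$$\sum_{j\ge0}3b_j^2\Big(e^{1-b_j^{1/2}}+(2/5)^{b_j^{1/4}-1}\Big)\le Cb^{-1/8},$$

for every $j$ the blocks of scale $j$ have size at most $b_j^{-1/2}\sqrt n$, and their chains have at most $b_j^{1/4}$ terms. By Proposition 2.2, on $G$ the blocks met by the path from $z$ to $p(z)$ form a chain. Hence

$$(3.2)\qquad \max_z d(z,p(z))\le\sqrt n\sum_{j\ge0}b_j^{-1/4}\le Cb^{-1/4}\sqrt n .$$

This bounds both the Hausdorff distance and the distance between the roots.

*Masses.* On $G$, we have $p(z)=Z_0$ unless the lineage of $z$ and $X$ visit a common block. The expected proportion of vertices $z$ for which they do is at most $\mathbb E[Q]\le3/b^2$.

Let $\hat\nu$ be the image of the uniform measure on $V$ under $z\mapsto Z_0$, and let $\nu$ be the uniform measure on $[1,m]$. Put $s=\lceil b^{-1/4}\sqrt n\rceil$, and take a maximal set of vertices of $T[m]$ at mutual distances greater than $2s$. If it has more than one point, the balls of radius $s$ around its points are disjoint and each contains at least $s$ vertices. We thus obtain a partition $\mathcal U$ of $T[m]$ into at most $2b^{5/4}$ sets of diameter at most $4s\le 8b^{-1/4}\sqrt n$.

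The partition depends only on $\mathcal F_m$ and $x(A_m)$. Since this exit is uniform given $\mathcal B$ and all the heads, conditioning on it does not change the law of the $y_i$. Given $\mathcal B$ and $x(A_m)$, the measure $\hat\nu$ therefore has mean $\nu$. The endpoints of the lineages of two independent uniform vertices have a joint law within total variation distance $Q$ of $\nu\otimes\nu$, by the coupling used in Proposition 2.3. Computing the probability that both endpoints lie in the same set of $\mathcal U$, we get

$$\mathbb E\sum_{U\in\mathcal U}\big(\hat\nu(U)-\nu(U)\big)^2\le\mathbb E[Q]\le\frac3{b^2}.$$

By Cauchy–Schwarz, $\mathbb E\sum_U|\hat\nu(U)-\nu(U)|\le Cb^{-3/8}$.

By Markov's inequality, outside an event of probability $Cb^{-1/8}$, this last sum and the proportion of exceptional vertices are both at most $b^{-1/4}$. Together with (3.2), this bounds the Prokhorov distance by $Cb^{-1/4}$ on $G$. Adding $\mathbb P[G^c]=(a_m-1)/m$ gives (3.1). $\square$

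3.2. *Some properties of the tree.* We now compare the neighborhood of the root with that of a typical vertex. Put

$$M_n(r)=\frac1{nr^2}\,\#\{z:\ d(z,\rho)<r\sqrt n\}.$$

PROPERTY 1. *For every $K>0$,*

$$(3.3)\qquad \limsup_{r\downarrow0}\ \limsup_{n\to\infty}\ \mathbb E[\min(M_n(r),K)]\le\frac14 .$$

PROOF. Fix $\varepsilon\in(0,1/4)$, and take $m=m(k)$ with $k=\lfloor\varepsilon^2/r^2\rfloor$. Below, $o(1)$ refers to the limit $n\to\infty$ followed by $r\downarrow0$. By Lemma 2.3, $(a-1)/m\to0$ in probability in this limit, and with probability $1-o(1)$,

$$(3.4)\qquad \varepsilon/r\le b\le2\varepsilon/r .$$

Let $H$ be the event that (3.4) and $G$ hold, that $X$ visits only simple blocks, and that $D\ge r\sqrt n$. Lemma 2.2 and Proposition 2.3 give $\mathbb P[H^c]\le2\varepsilon+o(1)$. On $H$, the distance from $\rho$ to $T[m]$ is $D$.

Work on $H$, and suppose that $d(z,\rho)<r\sqrt n$. The path from $z$ to $\rho$ then avoids $[1,m]$. Let $i$ be the smallest index of a block that it meets. The path passes through $X_i$ and through the vertex of $T[m_i]$ nearest to $z$, and it joins these two vertices inside $B_i$. In particular $X_i\in B_i$, so this block is simple.

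On its way from $z$ down to $B_i$, the path cannot use the entering edge of a block $B_j$ with $j>i$, since that edge also lies between $X_i$ and $\rho$. It therefore uses only closing edges to leave these blocks, and it arrives at $Z_i$. By Proposition 2.2(iii), $Z_i\le X_i$.

Let $D_i,D_i'$ be the contributions to $D,D'$ of the blocks of index greater than $i$. We have shown that one of the events

$$E_i=\big\{B_i\text{ simple},\ \ m_{i-1}<Z_i\le X_i,\ \ D_i+D_i'+X_i-Z_i<r\sqrt n\big\}$$

occurs.

By (2.5), given $\mathcal B$, the pair $(Z_i,X_i)$ is uniform on $[1,m_i]^2$ and independent of $(D_i,D_i')$. Apply Proposition 2.3 at the stopping time $m_i$. Given $\mathcal F_{m_i}$, a pair of labels $(\ell,\ell+j)$ in a simple block $B_i$ contributes to the probability of $E_i$ at most

$$\frac1{m_i^2}\Big[F_2\Big(\frac{(r\sqrt n-j)m_i}{n}\Big)+\frac{C\sqrt n}{m_i}+\frac{Cm_i}{n}\Big].$$

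Since $F_2(v)/v^2=\int_0^1se^{-vs}\,ds$ is decreasing, we may replace $m_i$ by $\ell$ in this bound.

For $\ell$ and $\ell+j$ to lie in the same simple block, the first choices of $\ell,\dots,\ell+j-1$ must all be forward. This has probability at most $(1-(\ell-1)/n)^j$. On (3.4), the sum $\sum_i\mathbb P[E_i\mid\mathcal F_m]$ is thus at most

$$\sum_{\ell>\varepsilon\sqrt n/r}\ \sum_{0\le j<r\sqrt n}\Big(1-\frac{\ell-1}n\Big)^j\Big[\frac1{\ell^2}F_2\Big(\frac{(r\sqrt n-j)\ell}{n}\Big)+\frac{C\sqrt n}{\ell^3}+\frac C{n\ell}\Big].$$

Use $\sum_j(1-(\ell-1)/n)^j\le n/(\ell-1)$. The second term then contributes at most $Cr^3/\varepsilon^3$, and the third tends to zero as $n\to\infty$. The same inequality dominates the tail of the first term, which is a Riemann sum converging to

$$\int_{\varepsilon/r}^\infty\frac{dt}{t^2}\int_0^re^{-tv}F_2(t(r-v))\,dv=\int_{\varepsilon/r}^\infty\frac{F_3(tr)}{t^3}\,dt\le r^2\int_0^\infty\frac{F_3(s)}{s^3}\,ds=\frac{r^2}4 .$$

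We conclude that

$$\mathbb E[\min(M_n(r),K)]\le K\,\mathbb P[H^c]+\mathbb E[M_n(r)\mathbb 1_H]\le2K\varepsilon+\tfrac14+o(1).$$

It remains to let $\varepsilon\downarrow0$. $\square$

PROPERTY 2. *If $z,z'$ are independent uniform vertices, then*

$$(3.24)\qquad \liminf_{r\downarrow0}\ \liminf_{n\to\infty}\ r^{-2}\,\mathbb P[d(z,z')\le r\sqrt n]\ge\frac12 .$$

PROOF. The root is uniform, so by symmetry we may take $z'$ to be the starting vertex, whose label is $1$. Choose $\varepsilon$ and $m$ as in the previous proof.

Let $H'\in\mathcal F_m$ be the event that (3.4) holds, that $(a-1)/m\le\varepsilon$, and that no backward edge chosen up to stage $m$ has its head in $[1,r\sqrt n]$. The points $(\eta_j,\tau_j)$ form a Poisson process of unit intensity on $\{0<y<t\}$. The expected number of them with $\eta_j\le r$ and $\tau_j\le2\varepsilon/r$ is at most $2\varepsilon$. By Lemma 2.3, $\mathbb P[H']\ge1-2\varepsilon-o(1)$.

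On $H'$, the labels up to $r\sqrt n$ are waiting singletons at stage $m$, and they form a path in $T[m]$. Suppose in addition that $G$ holds, and that $Z$ visits only simple blocks, none of which is visited by $X$. If $Z_0=j\le r\sqrt n$, Proposition 2.2 gives $d(1,z)\le j+D'$.

By (2.5), given $\mathcal B$, the pair $(X_0,Z_0)$ is uniform on $[1,m]^2$ and independent of the visits. Lemma 2.2 and Proposition 2.3 therefore give, on $H'$,

$$\mathbb P[d(1,z)\le r\sqrt n\mid\mathcal F_m]\ge\frac{1-\varepsilon}m\sum_{1\le j\le r\sqrt n}\Big[F_1\Big(\frac{(r\sqrt n-j)m}n\Big)-\frac Cb-\frac{Cm}n\Big].$$

For $0\le v\le2\varepsilon$ we have $F_1(v)\ge(1-\varepsilon)v$. As $n\to\infty$, the right-hand side is thus asymptotically at least $(1-\varepsilon)^2r^2/2-Cr^3/\varepsilon^2$, uniformly on $H'$. Divide by $r^2$, then let $r\downarrow0$ and $\varepsilon\downarrow0$. $\square$

PROPERTY 3. *Under (1.1), the total variation distance between the law of $T_n$ and its law for exponential weights tends to zero.*

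PROOF. Multiplying the weights by a constant, we may assume $h(0)=1$. Consider exponential weights first. By (2.2), the final potential of $u$ is the sum of spacings

$$\varphi(u)=\sum_{S\ni u,\ S\ne V}\frac{W_S}{|S|(n-|S|)},$$

in which the sizes $|S|$ are distinct. Since $(1-x)^{-1}\le e^{2x}$ for $0\le x\le1/2$,

$$\mathbb E\big[e^{n\varphi(u)/4}\big]\le\exp\Big(\sum_{s=1}^{n-1}\frac n{2s(n-s)}\Big)\le en .$$

With $\theta=12(\log n)/n$, all the final potentials are therefore less than $\theta$ with probability at least $1-e/n$.

On this event, each chosen edge has weight less than $\theta$, since its weight equals the potential of its tail just after it is chosen. The run of the algorithm is then unchanged if the weights that are at least $\theta$ are replaced by any other values that are at least $\theta$.

By (1.1), the squared Hellinger distance between the two laws of $\min(w(u,v),\theta)$ is $O(\theta^3)$. For the two arrays of truncated weights it is $O(n^2\theta^3)$, which tends to zero. The arrays can thus be coupled to agree with probability tending to $1$. When they agree and the potentials are less than $\theta$, the two trees coincide. $\square$

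3.3. *Representation of the scaling limit.* We construct the limit from the variables $\tau_j,\eta_j,S_j,\chi_j$ introduced around (2.7), with $\tau_0=0$.

Fix $k$, and define $J\subset\{1,\dots,k\}$ by downward recursion. The index $k$ belongs to $J$. An index $j<k$ belongs to $J$ if and only if $S_j$ contains no point $\chi_i$ with $i\in J$ and $i>j$.

Take disjoint copies of the segments $[\tau_{j-1},\tau_j]$, $1\le j\le k$, and proceed as follows.

1. Glue the right end of the $j$th segment to the point $\eta_j$, for every $j$.
2. Cut at $\chi_j$ for every $j\in J$. Each cut creates a left copy and a right copy of that point.
3. For $j\in J\setminus\{k\}$, glue the left copy of $\chi_j$ to the left end of the $(j+1)$st segment.

Let $\mathcal T_k$ be the resulting space, rooted at the left copy of $\chi_k$, with its path metric and normalized length measure.

THEOREM 3.2. *Each $\mathcal T_k$ is almost surely a real tree. As $k\to\infty$, these trees converge in law, for $d_{\rm GHP}$, to a compact rooted real tree $\mathcal T$ with a probability measure. For all weights satisfying (1.1),*

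$$\bar T_n\ \longrightarrow\ \mathcal T\qquad\text{in law, as }n\to\infty .$$

PROOF. By Property 3, it suffices to consider exponential weights. Fix $k$ and work on the first event of Lemma 2.3.

The first choices on $[1,m(k)]$ join each label to the next, except at the labels $m(j)$, where they point backward. In the construction of $T[m(k)]$, the edge of $A_{m(j)}$, $j<k$, is discarded exactly when this cluster contains the exit of one of its ancestors formed by stage $m(k)$. Such an exit is either the tail of a kept edge of a later cluster or the root of $T[m(k)]$. This is the recursion that defines $J$. When the edge of $A_{m(j)}$ is kept, it replaces the first choice of its tail, and it leads to $m(j)+1$. The root loses its first choice.

Hence $T[m(k)]$ is obtained by the discrete versions of steps 1–3. The limiting points $\tau_j,\eta_j,\chi_j$ are almost surely distinct. Realize the convergence in Lemma 2.3 almost surely. For large $n$, the pattern of cuts and gluings then agrees with the limiting one, and the rescaled lengths of the finitely many pieces converge. It follows that $\mathcal T_k$ is a tree and that $\bar T[m(k)]\to\mathcal T_k$ in law.

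Let $\Delta$ be the Lévy–Prokhorov distance between laws on the space of rooted measured spaces. By Theorem 3.1 and the last assertion of Lemma 2.3,

$$\lim_{k\to\infty}\ \limsup_{n\to\infty}\ \Delta(\bar T_n,\mathcal T_k)=0 .$$

By the triangle inequality, the laws of the $\mathcal T_k$ form a Cauchy sequence. They converge because the space is Polish, and the laws of the $\bar T_n$ have the same limit. The limit is a real tree, since real trees form a closed set. $\square$

COROLLARY 3.1. *The diameter and the height of $T_n$, divided by $\sqrt n$, converge in law to almost surely positive and finite limits. There is no $c>0$ for which $\mathcal T$ has the law of the rooted CRT with distances multiplied by $c$.*

PROOF. Let $\mu$ be the measure of $\mathcal T$, and put $M(r)=r^{-2}\mu\{z:d(z,\rho)<r\}$. Under $d_{\rm GHP}$, the mass of an open ball around the root is lower semicontinuous, and the $\mu\otimes\mu$ mass of $\{d(z,z')\le r\}$ is upper semicontinuous. Properties 1 and 2 therefore give, for every $K>0$,

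$$(3.25)\qquad \limsup_{r\downarrow0}\mathbb E[\min(M(r),K)]\le\frac14,\qquad \liminf_{r\downarrow0}r^{-2}\,\mathbb P[d(z,z')\le r]\ge\frac12,$$

where $z,z'$ are sampled from $\mu$.

The diameter and the height are continuous functionals. If $\mathcal T$ were a single point with positive probability, the first bound would fail for large $K$. This proves the first assertion.

Suppose now that $\mathcal T$ is the CRT with distances multiplied by $c$. By the formulas recalled in Section 2.1, both $\mathbb E[M(r)]$ and $r^{-2}\mathbb P[d(z,z')\le r]$ tend to $1/(2c^2)$, and $\mathbb E[M(r)^2]\le3/c^4$. The second bound in (3.25) forces $c\le1$.

On the other hand, $\min(x,K)\ge x-x^2/(4K)$ for $x\ge0$, so the first bound gives

$$\frac1{2c^2}-\frac3{4Kc^4}\le\frac14\qquad\text{for every }K>0 .$$

This forces $c\ge\sqrt2$, a contradiction. $\square$

REMARK. Proposition 2.1 also gives an exact way to simulate $T_n$ for exponential weights. The algorithm makes at most $2n-2$ steps, and each needs only a uniform head and a uniform tail. None of the $n(n-1)$ weights has to be generated.
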